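\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corD}{Corollary D}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[lemma]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbf Z}\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}\newcommand{\C}{\mathbf C}
\newcommand{\Fp}{\overline{\mathbf F}_p}\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbf H^3}\newcommand{\OO}{\mathscr O}
\newcommand{\KK}{\mathscr K}\newcommand{\DD}{\mathscr D}
\newcommand{\TT}{\mathcal T}\newcommand{\q}{\mathfrak q}
\newcommand{\eps}{\varepsilon}\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\nrd}{nrd}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
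\DeclareMathOperator{\val}{val}\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\vol}{vol}

\title{A torsion Labesse--Langlands formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A quadratic character divides an arithmetic hyperbolic $3$-orbifold into two
halves. We compute the difference between their torsion homology in terms of a
unit of the corresponding quadratic extension. This gives, in numerical form,
the torsion analogue of the Labesse--Langlands multiplicity formula asked for by
Bartel and Page. We use it to construct dihedral torsion classes for arbitrary
quadratic extensions.
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to show that torsion in the homology of arithmetic
groups obeys the simplest case of endoscopy, and to use this to prove that
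certain torsion classes exist.

Let $F$ be a number field with one complex place and $D$ a quaternion algebra
over $F$ ramified at every real place. Let $K\subset D$ be a quadratic extension
of $F$, with character $\omega$. At a suitable level, the value of $\omega$ on
the reduced norm splits the adelic quotient attached to $D^\times$ as
$Y=Y_+\sqcup Y_-$. Vign\'eras's isospectral manifolds \cite{Vi} come from
different components of such quotients. The Laplace spectra of $Y_+$ and $Y_-$
differ only by forms induced from $K$, and the multiplicity formula of Labesse
and Langlands \cite{LL} says by exactly how much; see also \cite{Ra2}.

Bartel and Page \cite{BP} began the corresponding study of integral homology.
They showed that $Y_+$ and $Y_-$ have the same homology away from the Hecke
eigensystems mod $p$ that are invariant under twisting by $\omega$. Assuming the
existence of Galois representations, they confined the primes at which the two
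can differ to an explicit set. These results do not say whether a difference
occurs, or how large it is. Bartel and Page ask \cite[\S1.3]{BP} whether a
torsion analogue of the full multiplicity formula can be formulated and proved.

We obtain:
\begin{enumerate}
\item an exact formula for the difference, at any level and with coefficients
of finite monodromy (Theorems A and B);
\item the existence of torsion classes induced from $K$, even when $K$ gives no
cohomology in characteristic zero (Theorem C and Corollary D).
\end{enumerate}

\subsection{The formula}
Write $c$ for the nontrivial automorphism of $K/F$. A \emph{type} is a set
$\Phi$ of embeddings $K\to\C$ containing exactly one extension of each embedding
of $F$. Put $\gamma^\Phi=\prod_{\tau\in\Phi}\tau(\gamma)$. The units $\gamma$ of
$K$ for which $\gamma/\gamma^c$ is a root of unity form a subgroup $\KK$ with
$\OO_K^\times/\KK\cong\Z$. Let $\eps$ be a generator of the quotient.

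For the first statement, suppose that $D$ is a division algebra unramified at
all finite places, that $F$ has narrow class number two, and that $K\subset D$
is the narrow Hilbert class field. Then $Y_+$ and $Y_-$ are the quotients of
$\HH$ by the unit groups of two maximal orders, the first containing $\OO_K$.
Take $\delta\in K^\times$ with $\delta^c=-\delta$ and write
$\delta\OO_K=\mathfrak d\OO_K$, with $\mathfrak d$ a fractional ideal of $F$.
Each type has a sign, defined by
$\delta^\Phi=\sgn(\Phi)\,\omega(\mathfrak d)N\mathfrak d$. The products
\[
A_\pm=\prod_{\substack{\Phi\text{ trivial on }\KK\\ \sgn(\Phi)=\pm1}}(1-\eps^\Phi)
\]
are rational integers. Let $h_K$ be the class number of $K$, and let $\reg$
denote the covolume of the free part of $H_1$ for the harmonic metric.

\begin{thmA}[Proved in \S\ref{ss:A}]
Suppose that $A_+A_-\neq0$. Then, up to orbifold primes,
\[
\frac{|H_1(Y_+,\Z)_{\rm tors}|}{|H_1(Y_-,\Z)_{\rm tors}|}\cdot
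\frac{\reg(Y_-)^2}{\reg(Y_+)^2}=\left|\frac{A_-}{A_+}\right|^{h_K/2}.
\]
\end{thmA}

An orbifold prime is one that divides the order of an isotropy group. The
qualification means that the square of the ratio of the two sides is a rational
number composed of such primes.

In general we allow any level $U$ on which $\omega\circ\nrd$ is trivial, and any
finite representation $\sigma$ of $U$ as coefficients; see \S\ref{s:not}, which
also covers the case $D=M_2(F)$. To these data we attach an explicit, finitely
supported function $n:\overline\Q^\times\to\Z$ (Definition \ref{df:n}). Its
values are the differences between the multiplicities of Laplace eigenvalues on
$Y_+$ and $Y_-$. The same integers turn out to govern the torsion.

\begin{thmB}[Proved in \S\ref{ss:B}]
Suppose that no eigensystem in $H^*(Y,\sigma)$ is invariant under twisting by
$\omega$. Let $p$ be a prime that is not an orbifold prime, $\val$ a $p$-adic
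valuation of $\overline\Q$, and $L$ a $p$-adic lattice in $\sigma$. Then
\[
\sum_j(-1)^{j+1}h\bigl(H^j(Y,L)\bigr)=\frac12\sum_\xi n(\xi)\val(1-\xi).
\]
\end{thmB}

If $H^j(Y,L)$ is finite, $h$ is the length of $H^j(Y_+,L)$ minus the length of
$H^j(Y_-,L)$. Otherwise it includes a regulator term (\S\ref{ss:h}). Each $\xi$
that occurs is the value at $\eps$ of a character
$\gamma\mapsto\chi(\gamma)\gamma^\Phi$ of $\OO_K^\times/\KK$, with $\chi$ of
finite order. This character is the obstruction to the existence of a Hecke
character of $K$ with infinity type $\Phi$ and ramification $\chi$. So
$\val(1-\xi)$ measures the power of $p$ modulo which that Hecke character exists.

\begin{remark}
Theorem B is numerical: its left side is a sum over all eigensystems mod $p$. We
do not prove an identity for each eigensystem separately; see \S\ref{s:rem}.
\end{remark}

\subsection{Dihedral classes}
Call an eigensystem \emph{self-twist} if $T_\q=0$ for all good primes $\q$ inert
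in $K$. Eisenstein systems and twists are defined in \S\ref{ss:hecke}.

\begin{thmC}[Proved in \S\ref{s:dih}]
Let $F$ and $D$ be as above, with $D$ split or not.
\begin{enumerate}
\item For every quadratic field $K\subset D$ and all but finitely many $p$,
infinitely many non-Eisenstein self-twist eigensystems, no two of them twists of
each other, occur in $H^*(Y_U,\Fp)$ as $U$ runs over levels prime to $p$.
\item For every $p\ge5$, infinitely many non-Eisenstein eigensystems, no two of
them twists of each other, occur in $H^*(Y_U,\Fp)$ as $U$ runs over all levels.
\end{enumerate}
\end{thmC}

The characteristic zero analogue of (2) is the existence of congruence covers
with positive first Betti number. That is known under conditions on $F$ and $D$
\cite{LS,Cl,Ra1} and, to our knowledge, is open in general.

\begin{corD}
Let $F$ be imaginary quadratic and $K$ any quadratic extension of $F$. For all
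but finitely many $p$ there are infinitely many irreducible representations
$G_F\to\GL_2(\Fp)$ induced from $G_K$, no two of them twists of each other, that
are modular of weight two and level prime to $p$.
\end{corD}

It is helpful to compare the situation over $\Q$. If $K$ is real quadratic,
modular forms become dihedral modulo the primes dividing certain numbers
$N(\eps^{k-1}-1)$; see \cite{Hi}. One explanation is that a theta series of
weight one can be multiplied by the Hasse invariant. No such device is available
for Bianchi groups. Moreover, unless $K$ is biquadratic, no cohomological cusp
form over $F$ is induced from $K$. The representations in Corollary D are then
not reductions of dihedral cohomological forms. We know of no earlier
construction of this kind for general $K$ and $p$.

\subsection{A guide to the paper}
In \S\ref{s:geo} we count closed geodesics on $Y$ with signs; only those coming
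from $K$ survive. In \S\ref{s:an} we deduce that the ratio of the analytic
torsions of $Y_+$ and $Y_-$ is the torsion of a few circles. Section
\ref{s:tors} converts this into Theorems A and B, and \S\ref{s:dih} shows that
the right side of Theorem B can be made nonzero.

The method of turning a comparison of spectra into a comparison of torsion by the
Cheeger--M\"uller theorem is due to Calegari and Venkatesh \cite{CV}, who applied
it to Jacquet--Langlands pairs. Lipnowski \cite{Li} applied it to base change.
The use of Hecke operators that exchange $Y_+$ and $Y_-$ to control regulators is
from \cite{BP}. The local transfer in \S\ref{s:geo} is from \cite{LL}, and
Proposition \ref{pr:spec} is a case of the formula proved there. We derive it
because we need the exact signs.

\section{Notation}\label{s:not}

\subsection{The fields}
Let $G=D^\times$ and $T=K^\times$, as groups over $F$. Since $K\subset D$, the
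field $K$ is totally complex and $\omega_v=\sgn$ at each real place. Fix a
complex embedding of $F$, and let $\tau_1,\tau_2$ be its extensions to $K$. For
$\gamma\in K^\times$ put
\[
\gamma_i=\tau_i(\gamma),\qquad \gamma_1/\gamma_2=e^{\ell(\gamma)+i\theta(\gamma)},
\qquad u(\gamma)=\gamma/\gamma^c .
\]
By Kronecker's theorem, $\KK$ is the kernel of $\ell$ on $\OO_K^\times$. It
contains $\OO_F^\times$ with finite index, and $\OO_K^\times/\KK\cong\Z$ by
Dirichlet's theorem. Choose $\eps$ with $\ell_0:=\ell(\eps)>0$.

Fix a type $\Phi_0$ containing $\tau_1$ and $\bar\tau_1$, and put
$\sgn(\Phi)=(-1)^{|\Phi\setminus\Phi_0|}$. Fix $\delta\in K^\times$ with
$\delta^c=-\delta$, and write $y(\gamma)=(\gamma-\gamma^c)/\delta\in F$. Then
\begin{equation}\label{eq:D}
\DD(\gamma):=\sum_\Phi\sgn(\Phi)\gamma^\Phi
=\prod_{\tau\in\Phi_0}\tau(\gamma-\gamma^c)
=\delta^{\Phi_0}N_{F/\Q}(y(\gamma)).
\end{equation}

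\subsection{The orbifolds}
For $U\subset G(\A_f)$ compact and open, let $Z_U=U\cap F^\times$ and
\[
Y=Y_U=G(F)\backslash(\HH\times G(\A_f))/U .
\]
Its components are the quotients of $\HH$ by the groups
$\Gamma_x=(G(F)\cap xUx^{-1})/Z_U$. The character $\omega\circ\nrd$ of $G(\A_f)$
is trivial on $G(F)$, because reduced norms are totally positive. Assume that it
is trivial on $U$. It then defines a function $Y\to\{\pm1\}$, with fibres
$Y_\pm$. These have the same volume, since Haar measure is invariant under right
translation.

Let $\sigma$ be a finite-dimensional representation of $U$ whose kernel is open
and contains $Z_U$. It is defined over a cyclotomic field $E$ and gives a flat
unitary bundle on $Y$. We always assume one of the following:
\begin{itemize}
\item \emph{Compact case.} $D$ is a division algebra.
\item \emph{Cuspidal case.} $D=M_2(F)$, the groups $\Gamma_x$ are torsion-free,
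and $\sigma$ has no invariants under the fundamental group of any cusp.
\end{itemize}
In the cuspidal case $F$ is imaginary quadratic. The heat operators are then of
trace class, and the $L^2$ harmonic forms compute $H^*(Y,\sigma)$
\cite{ARS1,ARS2}.

\subsection{Hecke operators}\label{ss:hecke}
A prime is \emph{good} if it lies outside a fixed finite set containing the
primes at which $D$, $K$, $U$ or $\sigma$ is ramified. The Hecke algebra is
generated over $\Z$ by the usual $T_\q$ and $S_\q^{\pm1}$ for good $\q$. The
adjoint of $T_\q$ is $S_\q^{-1}T_\q$. The operator $T_\q$ exchanges $Y_+$ and
$Y_-$ if $\q$ is inert in $K$, and the other generators preserve them. This
grades the Hecke algebra into \emph{even} and \emph{odd} parts.

An eigensystem with values in $\Fp$ is \emph{Eisenstein} if there are idele class
characters $\alpha,\beta$ of $F$, with values in $\Fp^\times$, such that
\[
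T_\q=\alpha(\q)+\beta(\q),\qquad N(\q)S_\q=\alpha(\q)\beta(\q)
\]
for almost all $\q$. Twisting by a character $\nu$ multiplies $T_\q$ by
$\nu(\q)$ and $S_\q$ by $\nu(\q)^2$.

\section{Closed geodesics}\label{s:geo}

\subsection{The signed count}
Let $f$ be the function $\tr\sigma$ on $U$, extended by zero to $G(\A_f)$. Let
$\gamma\in G(F)$ be loxodromic with axis $\mathscr A_\gamma$, and conjugate into
$U$ under $G(\A_f)$. Then $F(\gamma)$ is a field. (If $D$ is split, rational
eigenvalues would be units of an imaginary quadratic field, and so roots of
unity.) Define
\[
a(\gamma)=\int_{F(\gamma)^\times\backslash(\mathscr A_\gamma\times G(\A_f)/U)}
f(x^{-1}\gamma x)\,\omega(\nrd x),
\]
with respect to length, the quotient being an orbifold for
$F(\gamma)^\times/Z_U$. This depends only on the conjugacy class of $\gamma$ in
$G(F)/Z_U$, and we put $a(\gamma)=0$ if $\gamma$ is not conjugate into $U$.

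For a loxodromic $g\in\Gamma_x$, let $\ell^\flat(g)$ be the orbifold length of
the quotient of its axis by its centralizer. Unfolding the integral shows that
$a(\gamma)$ is the sum of $\omega(\nrd x)\,\ell^\flat(g)\tr\sigma(x^{-1}gx)$ over
the components of $Y$ and the classes $g$ in $\Gamma_x$ that are
$G(F)$-conjugate to $\gamma$. Here we use that the centralizer of $\gamma$ in
$G(F)/Z_U$ is $F(\gamma)^\times/Z_U$, because $\gamma$ has nonzero trace.

\begin{lemma}\label{le:van}
We have $a(\gamma)=0$ unless $F(\gamma)\cong K$.
\end{lemma}

\begin{proof}
A finite idele $b$ of $F(\gamma)$ acts on the domain of integration, preserving
length and multiplying the integrand by $\omega(Nb)$. If $F(\gamma)\not\cong K$,
the idele class character $\omega\circ N$ is nontrivial, and so it is nontrivial
on the finite ideles.
\end{proof}

The remaining classes are represented, once each, by the
$\gamma\in\OO_K^\times/Z_U$ with $\ell(\gamma)>0$. Also $a(\gamma^c)=a(\gamma)$,
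since $\gamma^c$ is conjugate to $\gamma$. For factorizable $f$ we have
\begin{equation}\label{eq:fact}
a(\gamma)=C\prod_{v<\infty}O_v(\gamma),\qquad
O_v(\gamma)=\int_{T_v\backslash G_v}f_v(x^{-1}\gamma x)\,\omega_v(\nrd x)\,dx .
\end{equation}
The groups $U$ and $T_U=T(\A_f)\cap U$ have measure one, and $C$ is the length of
$T(F)\backslash(\mathscr A_\gamma\times T(\A_f)/T_U)$. It is independent of
$\gamma$ and $f$.

\begin{lemma}\label{le:fl}
Suppose that $K/F$ is unramified at $v$ and that
$U_v=\GL_2(\OO_v)\supset\OO_{K,v}^\times$. Let $q$ be the size of the residue
field $k_v$. Let $\gamma\in\OO_{K,v}^\times$, with $\gamma-\gamma^c$ of finite
valuation $m$.
\begin{enumerate}
\item If $f_v=1_{U_v}$, then $O_v(\gamma)=(\omega_v(\varpi)q)^m$.
\item Suppose that $v$ splits in $K$ and that $f_v$ is the character of the
principal series of $\GL_2(k_v)$ induced from
$\mathrm{diag}(a,d)\mapsto\eta(a/d)$. Then
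$O_v(\gamma)=q^m\bigl(\eta(u(\gamma))+\eta(u(\gamma))^{-1}\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\omega$ for $\omega_v(\varpi)$. The $T_v$-orbits of lattices fixed by
$\gamma$ correspond to the orders of conductor $\varpi^j$ in $K_v$, for
$0\le j\le m$. The $j$th orbit has sign $\omega^j$. Its measure is $1$ for $j=0$
and $(q-\omega)q^{j-1}$ otherwise. The resulting sum telescopes to
$(\omega q)^m$.

Part (2) is clear for $m=0$. For $m>0$ the reduction of $\gamma$ is scalar when
$j<m$, and a scalar times a nontrivial unipotent when $j=m$. The total is
$q^{m-1}(q+1)+(q-1)q^{m-1}=2q^m$.
\end{proof}

We use the following transfer theorem \cite[Lemma 2.1]{LL}: for
$f_v\in C_c^\infty(G_v)$, the function
\[
f_v^T(\gamma)=\omega_v(y(\gamma))\,|y(\gamma)|_v\,O_v(\gamma)
\]
extends to a locally constant function on $T_v$. (At split places this is the
usual descent formula. If $D_v$ is a division algebra, $O_v$ vanishes near the
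centre.) In case (1) of Lemma \ref{le:fl}, $f_v^T$ is a nonzero constant on
$\OO_{K,v}^\times$, and this constant is $1$ for almost all $v$.

By the product formula,
$\prod_{v<\infty}\omega_v(y)|y|_v=N_{F/\Q}(y)^{-1}$ for $y\in F^\times$. So
\eqref{eq:D} and \eqref{eq:fact} give
\begin{equation}\label{eq:phi}
a(\gamma)=\varphi(\gamma)\DD(\gamma),\qquad
\varphi=\frac{C}{\delta^{\Phi_0}}\prod_{v<\infty}f_v^T .
\end{equation}
This defines $\varphi$ for every $f$ by linearity. It is a locally constant
function on the closure of $\OO_K^\times$ in $\widehat\OO_K^\times$.

\subsection{The multiplicities}
\begin{df}\label{df:n}
Put $\kappa=[\KK:Z_U]$ and expand
$\varphi=(\ell_0/\kappa)\sum_\chi m(\chi)\chi$, a finite sum over characters of
that closure. Call $(\chi,\Phi)$ \emph{admissible} if $\chi(\zeta)\zeta^\Phi=1$
for all $\zeta\in\KK$. Set
\[
n(\xi)=\sum_{\substack{(\chi,\Phi)\text{ admissible}\\ \chi(\eps)\eps^\Phi=\xi}}
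\sgn(\Phi)\,m(\chi).
\]
\end{df}

The function $n$ is supported on algebraic units and is linear in $f$. The
function $\varphi(\gamma)\gamma^\Phi$ is invariant under $Z_U$. Orthogonality on
$\KK/Z_U$ therefore gives, for $k\ne0$,
\begin{equation}\label{eq:orth}
\sum_{\ell(\gamma)=k\ell_0}\varphi(\gamma)\gamma^\Phi
=\ell_0\sum_{\chi:\ (\chi,\Phi)\text{ admissible}}
m(\chi)\bigl(\chi(\eps)\eps^\Phi\bigr)^k .
\end{equation}
Here and below, such sums run over $\gamma\in\OO_K^\times/Z_U$. Put
\[
b(\gamma)=\frac{a(\gamma)}{2\cosh\ell(\gamma)-2\cos\theta(\gamma)}
=a(\gamma)\frac{|\gamma_1\gamma_2|}{|\gamma_1-\gamma_2|^2}.
\]

\begin{lemma}\label{le:sums}
For $k\neq0$,
\begin{align}
\sum_{\ell(\gamma)=k\ell_0}a(\gamma)&=\ell_0\sum_\xi n(\xi)\xi^k,\label{eq:a}\\
\sum_{\ell(\gamma)=k\ell_0}b(\gamma)
&=\ell_0\sum_{|\alpha|=1}n(\alpha e^{-\ell_0})\alpha^k,\label{eq:b}\\
\sum_{\ell(\gamma)=k\ell_0}2\cos\theta(\gamma)\,b(\gamma)
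&=-\ell_0\sum_{|\alpha|=1}n(\alpha)\alpha^k.\label{eq:c}
\end{align}
Moreover $n(\xi)=n(\xi^{-1})=n(\bar\xi)$, and $n(\xi)=0$ unless $|\xi|$ is $1$ or
$e^{\pm\ell_0}$.
\end{lemma}

\begin{proof}
Summing \eqref{eq:orth} over $\Phi$ with signs gives \eqref{eq:a}. Write
$\DD(\gamma)=P(\gamma)|\gamma_1-\gamma_2|^2$, where $P$ is the product of the
factors in \eqref{eq:D} above the real places. Then
$b=\varphi P|\gamma_1\gamma_2|$, and
\[
\sum_{\Phi\ni\tau_i,\bar\tau_j}\sgn(\Phi)\gamma^\Phi
=(-1)^{i+j}P(\gamma)\gamma_i\bar\gamma_j .
\]
Since $\eps$ is a unit, a type containing $\tau_i$ and $\bar\tau_j$ has
$|\eps^\Phi|=|\eps_i\eps_j|/|\eps_1\eps_2|$. This is $e^{\ell_0}$, $1$ or
$e^{-\ell_0}$, according as $i=j=1$, $i\ne j$, or $i=j=2$. Now
\[
b=e^{\ell}\varphi P\gamma_2\bar\gamma_2,\qquad
2\cos\theta\cdot b=\varphi P(\gamma_1\bar\gamma_2+\gamma_2\bar\gamma_1),
\]
so \eqref{eq:b} and \eqref{eq:c} follow from \eqref{eq:orth}.

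All three left sides are even in $k$, as one sees from $\gamma\mapsto\gamma^c$.
The symmetries of $n$ follow.
\end{proof}

\section{Analytic torsion}\label{s:an}

\subsection{The trace formula}
Let $\Delta_j$ be the Laplacian on $\sigma$-valued $j$-forms, and put
$g_t(x)=(4\pi t)^{-1/2}e^{-x^2/4t}$. On a component $\Gamma\backslash\HH$, with
holonomy $\rho$, we have
\begin{align*}
\Tr e^{-t\Delta_0}&=I_0(t)
+e^{-t}\Bigl(c_0t^{-1/2}+\sum_{[g]}w(g)\,g_t(\ell(g))\Bigr),\\
\Tr e^{-t\Delta_1}-\Tr e^{-t\Delta_0}&=I_1(t)+c_1t^{-1/2}
+\sum_{[g]}2\cos\theta(g)\,w(g)\,g_t(\ell(g)).
\end{align*}
The sums are over loxodromic classes, and
\[
w(g)=\frac{\ell^\flat(g)\tr\rho(g)}{2\cosh\ell(g)-2\cos\theta(g)} .
\]
The term $I_j(t)$ is $\vol\cdot\dim\rho$ times a universal function, and
$c_0,c_1$ are constants.

For closed manifolds this is \cite[Theorem 2]{Fr}, with $c_0=c_1=0$. An elliptic
class has the same orbital integrals, with $\ell=0$, and so contributes to $c_0$
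and $c_1$.

The parabolic elements also contribute only to $c_0$ and $c_1$, as we now check.
Let $k(z)$ be the pointwise trace of the heat kernel of $\HH$ between $(0,1)$ and
its translate by $z\in\C$. It is a radial Schwartz function. A cusp with lattice
$\Lambda$ contributes a constant multiple of
\[
\int_0^\infty\sum_{\lambda\in\Lambda\setminus0}\tr\rho(\lambda)\,k(\lambda/y)\,
\frac{dy}{y^3}.
\]
As $\rho|_\Lambda$ is a sum of nontrivial characters, Poisson summation shows
that the sum is bounded for large $y$. Insert $y^{-s}$ and let $s\to0$. The
result is the value at $s=0$ of the entire function
$\sum\tr\rho(\lambda)|\lambda|^{-2-s}$, times a constant multiple of
$\int_\C k$. This last integral is the Harish-Chandra transform of the heat
kernel at the identity. It is therefore obtained by putting $\ell=\theta=0$ in
$e^{-t}g_t(\ell)$ for $\Delta_0$, and in $(e^{-t}+2\cos\theta)g_t(\ell)$ for
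$\Delta_1$.

Write $\Tr^\omega$ for the trace on $Y_+$ minus the trace on $Y_-$.

\begin{prop}\label{pr:spec}
We have
\begin{align*}
\Tr^\omega e^{-t\Delta_0}
&=\frac12\sum_{s\in\R}n\bigl(e^{(is-1)\ell_0}\bigr)e^{-t(1+s^2)},\\
\Tr^\omega e^{-t\Delta_1}-\Tr^\omega e^{-t\Delta_0}
&=-\frac12\sum_{s\in\R}n\bigl(e^{is\ell_0}\bigr)e^{-ts^2}.
\end{align*}
In particular, $n$ takes integer values and
$\dim H^1(Y_+,\sigma)-\dim H^1(Y_-,\sigma)=-n(1)/2$.
\end{prop}

\begin{proof}
The terms $I_j$ cancel. By Lemma \ref{le:van} and \eqref{eq:b}, the loxodromic
part of $e^t\Tr^\omega e^{-t\Delta_0}$ is
\[
\frac12\sum_{|\alpha|=1}n(\alpha e^{-\ell_0})
\sum_{k\ne0}\ell_0\,\alpha^kg_t(k\ell_0).
\]
Poisson summation gives
$\sum_{k\in\Z}\ell_0\alpha^kg_t(k\ell_0)=\sum_{e^{is\ell_0}=\alpha}e^{-ts^2}$.
So the first identity holds up to a multiple of $e^{-t}t^{-1/2}$. Both of its
sides are Laplace transforms of discrete measures, while $e^{-t}t^{-1/2}$ is the
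transform of a continuous one. The multiple is therefore zero. The second
identity follows in the same way from \eqref{eq:c}.

Now compare coefficients. By Lemma \ref{le:sums} the terms $s$ and $-s$ are
equal, so every $n(\xi)$ is, up to sign, a difference of multiplicities. The term
$s=0$ gives the last assertion.
\end{proof}

\subsection{The ratio of torsions}
The analytic torsion is
$\TT=(\det{}'\Delta_0)^{3/2}(\det{}'\Delta_1)^{-1/2}$, where the determinants are
zeta-regularized and omit the zero eigenvalues.

\begin{prop}\label{pr:an}
If $n(1)=0$, then
$\TT(Y_+)/\TT(Y_-)=\prod_\xi|1-\xi|^{n(\xi)/2}$.
\end{prop}

\begin{proof}
Let $|\alpha|=1$ and $r\ge0$, with $(\alpha,r)\ne(1,0)$. The regularized product
of $s^2+r^2$, over the real $s$ with $e^{is\ell_0}=\alpha$, is a determinant on a
circle. Its value is
\[
2\cosh r\ell_0-2\operatorname{Re}\alpha
=|1-\alpha e^{-r\ell_0}|\,|1-\alpha^{-1}e^{r\ell_0}|.
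\]
Apply this with $r=1$ and $r=0$ to Proposition \ref{pr:spec}. The ratio between
$Y_+$ and $Y_-$ of $\det{}'\Delta_0$ is
$\prod_{|\xi|\ne1}|1-\xi|^{n(\xi)/2}$. The ratio of
$\det{}'\Delta_1/\det{}'\Delta_0$ is $\prod_{|\xi|=1}|1-\xi|^{-n(\xi)}$. Since
$\TT=\det{}'\Delta_0\cdot(\det{}'\Delta_1/\det{}'\Delta_0)^{-1/2}$, the result
follows.
\end{proof}

\section{Comparison of the torsion on the two halves}\label{s:tors}

\subsection{The Cheeger--M\"uller theorem}\label{ss:CM}
Choose an open normal subgroup $U'\subset\ker\sigma$ such that $M=Y_{U'}$ is a
manifold. The finite group $Q=U/Z_UU'$ acts on $M=M_+\sqcup M_-$ by
orientation-preserving isometries, with quotient $Y$. In the cuspidal case we
triangulate a truncation of $M$; otherwise we triangulate $M$. We do this
equivariantly, so that the stabilizer of a cell fixes it pointwise. Put
\[
C^*(Y_\pm,\sigma)=(C^*(M_\pm,\Z)\otimes\sigma)^Q .
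\]
The line
\[
\mathscr L_\pm=\bigotimes_j\det C^j(Y_\pm,\sigma)^{(-1)^j}
\cong\bigotimes_j\det H^j(Y_\pm,\sigma)^{(-1)^j}
\]
has, over $\C$, two norms. One comes from declaring the cells of $M$ orthonormal,
and the other from harmonic forms. The Cheeger--M\"uller theorem states that
\begin{equation}\label{eq:CM}
\|\cdot\|_{\rm harm}=\TT(Y_\pm)\,\|\cdot\|_{\rm cell}.
\end{equation}
For closed manifolds this is \cite{Ch,Mu}. For orientation-preserving finite
group actions in odd dimension it is \cite{LR,Lu}. In the cuspidal case it is
\cite[Corollary 12.2]{ARS1}, which applies to bundles that are acyclic on the
cusps; see the introduction of \cite{ARS2}. That result uses cochains relative to
the boundary. This makes no difference, because an acyclic unitary bundle on a
$2$-torus has trivial torsion.

\subsection{Proof of Theorem A}\label{ss:A}
Take $\sigma$ trivial and $U$ the units of the completion of a maximal order
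containing $\OO_K$. Then $T_U=\widehat\OO_K^\times$, so $C=h_K\ell_0/\kappa$.

The number of real places is even and positive, and
$|\delta^\Phi|^2=|N_{K/\Q}\delta|=(N\mathfrak d)^2$. Hence
$\delta^\Phi=\pm N\mathfrak d$, and we may choose $\Phi_0$ with
$\delta^{\Phi_0}=\omega(\mathfrak d)N\mathfrak d$. The two definitions of
$\sgn(\Phi)$ then agree. The Galois group of $\Q$ permutes the types, preserving
signs and triviality on $\KK$. So $A_\pm\in\Z$.

Put $\mathfrak f=y(\gamma)\mathfrak d$. By Lemma \ref{le:fl},
\[
\prod_vO_v(\gamma)=\omega(\mathfrak f)N\mathfrak f
=N_{F/\Q}(y(\gamma))\,\omega(\mathfrak d)N\mathfrak d=\DD(\gamma).
\]
Thus $m(1)=h_K$, and $m(\chi)=0$ for $\chi\neq1$. The hypothesis gives $n(1)=0$,
and Proposition \ref{pr:an} becomes
$\TT(Y_+)/\TT(Y_-)=|A_+/A_-|^{h_K/2}$. With trivial coefficients, \eqref{eq:CM}
says that $\TT=\vol\cdot\reg^2/|H_{1,\rm tors}|$ up to orbifold primes
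\cite[\S5.1]{CV}. The volumes are equal, and the theorem follows.\qed

\subsection{The invariant $h$}\label{ss:h}
Let $\OO$ be the valuation ring of the completion of $E$ at $\val$. Normalize
lengths by $\len(\OO/x)=\val(x)$. For a map of $\OO$-modules with finite kernel
and cokernel, put $\ind=\len(\mathrm{coker})-\len(\ker)$.

Let $N=N_+\oplus N_-$ be a graded Hecke module, finitely generated over $\OO$.
Suppose that some odd operator $X$ is bijective on $N[1/p]$. Write
$X_+:N_+\to N_-$ and $X_-:N_-\to N_+$ for its two halves, and set
\[
h(N)=\tfrac12\bigl(\ind X_--\ind X_+\bigr).
\]
This does not depend on $X$. Indeed, if $X'$ is another choice, then
$X_-X'_+=X'_-X_+$, and the index is additive. If $N$ is finite,
$h(N)=\len N_+-\len N_-$. If $N$ is free, $2h(N)$ is the valuation of a ratio of
determinants, like the regulator constants of \cite{BP}. Put
\[
e(L)=\sum_j(-1)^{j+1}h(H^j(Y,L)).
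\]

\begin{lemma}\label{le:dual}
If $p$ is not an orbifold prime and $e(L)$ is defined, then $e(L^\vee)=e(L)$.
\end{lemma}

\begin{proof}
Under Poincar\'e duality, the free part of $H^j(Y,L^\vee)$ is dual to that of
$H_c^{3-j}(Y,L)$. Its torsion part is dual to that of $H_c^{4-j}(Y,L)$. The
transpose of an odd operator is odd. Duality changes the sign of $h$ on free
modules and preserves it on finite ones. So $e(L^\vee)$ equals $e(L)$ computed
with compact supports.

In the cuspidal case the discrepancy is an alternating sum of lengths of the
cohomology of boundary tori. It vanishes. To see this, extend scalars and reduce
to a nontrivial character of $\Z^2$. The cochain complex is then the cone of an
endomorphism of a complex with finite cohomology.
\end{proof}

\subsection{Proof of Theorem B}\label{ss:B}
By hypothesis, a suitable integral combination $X$ of the $T_\q$, for inert $\q$,
is bijective on $H^*(Y,\sigma)$. In particular $n(1)=0$, by Proposition
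\ref{pr:spec}.

\emph{Integral bases.} Each $g\in Q$ has Lefschetz number zero on $M_\pm$. In the
compact case its fixed set is a closed manifold of odd dimension. In the cuspidal
case $Q$ acts freely and $\chi(M_\pm)=0$. The modules $C^j(M_\pm,\Z_{(p)})$ are
projective over $\Z_{(p)}[Q]$, because $p$ is not an orbifold prime. Projective
modules with the same character are isomorphic, so there are
$\Z_{(p)}[Q]$-isomorphisms
\[
\iota_\pm:C^{\rm even}(M_\pm,\Z_{(p)})\longrightarrow C^{\rm odd}(M_\pm,\Z_{(p)}).
\]
They determine elements $e_\pm\in\mathscr L_\pm$, defined over $E$. Each is an
$\OO$-basis of the determinant of $C^*(Y_\pm,L)$. Moreover,
$\|e_\pm\|_{\rm cell}^{-2}$ is the determinant of
${}^t\iota_\pm\iota_\pm$ on $C^{\rm even}(Y_\pm,\sigma)$. This is an element of
$E$ of valuation zero, since ${}^t\iota_\pm\iota_\pm$ is an automorphism of
$C^{\rm even}(Y_\pm,L)$.

The operator $X$ induces maps between $\mathscr L_+$ and $\mathscr L_-$. Write
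\[
Xe_+=\alpha e_-,\qquad Xe_-=\beta e_+,\qquad x=\alpha/\beta\in E^\times .
\]

\emph{The $p$-adic size of $x$.} Over a discrete valuation ring, the determinant
of a complex is the alternating product of the determinants of its cohomology
groups. Hence $\val\alpha=\sum_j(-1)^j\ind(X_+|H^j)$, and likewise for $\beta$.
So $\val x=2e(L)$. Since $X$ and $\iota_\pm$ are defined over $\Q$, the complex
conjugate $\bar x$ is the same invariant for $\bar\sigma\cong\sigma^\vee$. By
Lemma \ref{le:dual},
\[
\val(x\bar x)=4e(L).
\]

\emph{The archimedean size of $x$.} On harmonic forms, $X$ commutes with its
adjoint. Restricting $X^*X=XX^*$ to $Y_+$ shows that $|\det X_+|=|\det X_-|$ in
each degree. Therefore $|x|=\|e_+\|^2_{\rm harm}/\|e_-\|^2_{\rm harm}$. By
\eqref{eq:CM} and Proposition \ref{pr:an},
\[
x\bar x=x_0\prod_\xi\bigl((1-\xi)(1-\bar\xi)\bigr)^{n(\xi)},
\]
where $x_0=\|e_+\|_{\rm cell}^4/\|e_-\|_{\rm cell}^4$ has valuation zero. This is
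an identity of algebraic numbers. Take valuations and use $n(\bar\xi)=n(\xi)$. We
obtain $4e(L)=2\sum n(\xi)\val(1-\xi)$.\qed

\begin{cor}\label{co:ex}
Suppose that $p$ is not an orbifold prime, that $n(1)=0$, and that
$\sum n(\xi)\val(1-\xi)\ne0$. Then a self-twist eigensystem occurs in
$H^*(Y,L\otimes\Fp)$.
\end{cor}

\begin{proof}
Suppose not. Decompose $H^*(Y,L)$ according to the maximal ideals of the
$\OO$-algebra generated by the even operators. If such an ideal contained
$T_\q^2$ for every good inert $\q$, any maximal ideal of the full Hecke algebra
above it would give a self-twist system. So on each summand some inert $T_\q$ is
bijective. Theorem B therefore applies, and $h$ vanishes on each summand. This is
a contradiction.
\end{proof}

\section{Dihedral torsion classes}\label{s:dih}

Both parts of Theorem C come from the following statement.

\begin{prop}\label{pr:dih}
Let $U_0=\prod U_{0,v}$ be a level that contains $\widehat\OO_F^\times$ and has
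torsion-free groups $\Gamma_x$. Let $\gamma\in\OO_K^\times\cap U_0$, and let
$p\ge5$ be such that $u(\gamma)\not\equiv\pm1$ modulo every prime of $K$ above
$p$. Then infinitely many non-Eisenstein self-twist eigensystems, no two of them
twists of each other, occur in $H^*(Y_{U'},\Fp)$ for levels $U'\subset U_0$.

We may take $U'_v=U_{0,v}$ at each $v\mid p$ that is unramified in $K$ and has
$U_{0,v}=\GL_2(\OO_v)\supset\OO_{K,v}^\times$.
\end{prop}

\begin{proof}
Since $\gamma$ is not central and lies in a torsion-free lattice,
$\ell(\gamma)=k\ell_0$ with $k\ne0$. Let
\[
\gamma_\infty=\lim_{N\to\infty}\gamma^{p^{N!}}\in\widehat\OO_K^\times\cap U_0
\]
be the prime-to-$p$ part of $\gamma$. At $v\nmid p$, the element
$u(\gamma_\infty)$ differs from $u(\gamma)$ by a root of unity, so it has
infinite order. At $v\mid p$ it is congruent to $u(\gamma)$. In particular
$u(\gamma_\infty)\ne\pm1$ at every finite place.

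\emph{Step 1: the central character.} There is an $a\geq1$ such that infinitely
many primes $\q$ have $N\q-1$ exactly divisible by $2^a$. For each, choose a
character of $(\OO_F/\q)^\times$ of order $2^a$. It takes the value $-1$ at $-1$.
Infinitely many of these characters have the same restriction to $\OO_F^\times$.

So there are infinitely many disjoint pairs $\{\q_1,\q_2\}$ of primes, unramified
in $K$ and prime to $p$, with the following property. There is a character
$\eta=\prod\eta_v$ of $\widehat\OO_F^\times$, trivial on $\OO_F^\times$ and
ramified only at $\q_1$ and $\q_2$, with $\eta_{\q_1}(-1)=\eta_{\q_2}(-1)=-1$.
Fix such a pair.

\emph{Step 2: the level.} Let $S$ consist of $\q_1$, $\q_2$ and the finite places
at which the hypotheses of Lemma \ref{le:fl} fail for $U_0$. For $v\in S$, take a
small open normal subgroup $J_v$ of $U_{0,v}$ and put
$U_v=\langle\gamma_\infty\rangle\OO_v^\times J_v$. Then $\omega_v\circ\nrd$ is
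trivial on $U_v$, and $U_v/J_v$ is abelian. Let $f_v$ be supported on
$\gamma_\infty\OO_v^\times J_v$, with $f_v(\gamma_\infty zj)=\eta_v(z)$. It is a
linear combination of characters of $U_v/J_v$ that restrict to $\eta_v$ on
$\OO_v^\times$.

As $u(\gamma_\infty)\ne\pm1$, the class of $\gamma_\infty$ in $G_v/F_v^\times$ is
closed and its stabilizer is $T_v$. So if $J_v$ is small and
$x^{-1}\gamma_\infty x=\gamma_\infty zj$, then $x$ is close to $T_v$ and $z$ is
close to $1$. The integrand of $O_v(\gamma_\infty)$ is then $1$ on its support,
and $f_v^T(\gamma_\infty)\neq0$.

Now let $\zeta\in\KK\setminus\OO_F^\times$. At $\q_1$ we have
$u(\zeta\gamma_\infty)\ne u(\gamma_\infty)^{\pm1}$, because $u(\zeta)$ is a
nontrivial root of unity and $u(\gamma_\infty)$ has infinite order. Shrinking
$J_{\q_1}$, we may assume that $f^T_{\q_1}(\zeta\gamma_\infty)=0$ for all such
$\zeta$.

Outside $S$ put $U_v=U_{0,v}$ and $f_v=1_{U_v}$, with one exception if $D$ is
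split. In that case $[F(\mu_p):F]\ge3$. By Chebotarev's theorem there is an inert
prime $v_0\notin S$, prime to $p$, with
\[
Nv_0\ge5,\qquad Nv_0\not\equiv-1\pmod p,\qquad u(\gamma)\not\equiv1\pmod{v_0}.
\]
The order of $u(\gamma)$ modulo $v_0$ divides $Nv_0+1$, so it is prime to $p$.
Hence $u(\gamma_\infty)\equiv u(\gamma)$ modulo $v_0$. The cuspidal
representations of $\mathrm{PGL}_2(k_{v_0})$ have traces
$-\vartheta(u(\gamma))-\vartheta(u(\gamma))^{-1}$ at $\gamma_\infty$. Here
$\vartheta$ runs over the characters of the group of norm one elements, with
$\vartheta^2\ne1$. Choose $\vartheta$ so that this trace is nonzero, and let
$f_{v_0}$ be the character of the corresponding representation. Then
$O_{v_0}(\gamma_\infty)$ is this trace. By strong approximation for unipotent
groups, any $\sigma$ with this factor at $v_0$ is in the cuspidal case.

Thus $Z_U=\OO_F^\times$, and $f=\prod f_v$ is a linear combination of characters
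of representations $\sigma$ of the kind allowed in \S\ref{s:not}, all with
central character $\eta$. The function $\varphi$ attached to $f$ satisfies
\begin{equation}\label{eq:nv}
\varphi(\gamma_\infty)\ne0,\qquad
\varphi(\zeta\gamma_\infty)=0\quad(\zeta\in\KK\setminus\OO_F^\times).
\end{equation}

\emph{Step 3: $n$ does not cancel on residue classes.} For a unit $\xi$, let
$[\xi]$ be the root of unity of order prime to $p$ that is congruent to $\xi$.
Let $(\chi,\Phi)$ be admissible and $\xi=\chi(\eps)\eps^\Phi$. Then
$\xi^k=\chi(\gamma)\gamma^\Phi$, and so
$[\xi]^k=\chi(\gamma_\infty)[\gamma^\Phi]$. Orthogonality on $\KK/\OO_F^\times$
and \eqref{eq:nv} give
\begin{align*}
\ell_0\sum_\xi n(\xi)[\xi]^k
&=\sum_{\zeta\in\KK/\OO_F^\times}\varphi(\zeta\gamma_\infty)
\sum_\Phi\sgn(\Phi)\zeta^\Phi[\gamma^\Phi]\\
&=\varphi(\gamma_\infty)\prod_{\tau\in\Phi_0}\bigl([\tau\gamma]-[\tau\gamma^c]\bigr).
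\end{align*}
This is nonzero, since $u(\gamma)\not\equiv1$ above $p$. By linearity the left
side is nonzero for one of the representations that make up $f$. Call it
$\sigma_0$, and let $n_0$ be its multiplicity function. There is then a root of
unity $\xi_0$ of order prime to $p$ such that
\[
s:=\sum_{[\xi]=\xi_0}n_0(\xi)\neq0 .
\]

\emph{Step 4: an auxiliary prime.} Let $z=\xi_0^{-1}z_0$, where $z_0$ is a root
of unity of large $p$-power order. For $\xi$ in the support of $n_0$, we then
have $\val(1-z\xi)=\val(1-z_0)>0$ if $[\xi]=\xi_0$, and $\val(1-z\xi)=0$
otherwise.

Let $w$ be the number of roots of unity in $K$. By \cite{Pe}, there is a positive
density of primes $\mathfrak Q$ of $K$ modulo which the order of $u(\eps)^w$ is
divisible by the order of $z$. Choose one that lies over a split prime $\q$, good
for $\sigma_0$ and prime to $p$. There is a character $\eta'$ of
$(\OO_K/\mathfrak Q)^\times$ that is a $w$th power and has $\eta'(u(\eps))=z$. It
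is trivial on $u(\KK)$.

Let $\sigma_1$ be the tensor product of $\sigma_0$ with the principal series at
$\q$ attached to $\eta'$. By Lemma \ref{le:fl}, passing from $\sigma_0$ to
$\sigma_1$ multiplies $a(\gamma')$ by $z^j+z^{-j}$ whenever
$\ell(\gamma')=j\ell_0$. By \eqref{eq:a}, the multiplicity function of $\sigma_1$
is $n_1(\xi)=n_0(z\xi)+n_0(z^{-1}\xi)$. Using $n_0(\xi^{-1})=n_0(\xi)$, we find
that $n_1(1)=0$ and
\[
\frac12\sum n_1(\xi)\val(1-\xi)=\sum n_0(\xi)\val(1-z\xi)=s\cdot\val(1-z_0)\ne0 .
\]
By Corollary \ref{co:ex}, a self-twist eigensystem occurs with coefficients in a
reduction of $\sigma_1$. By the Hochschild--Serre spectral sequence it occurs in
$H^*(Y_{U'},\Fp)$, where $U'\subset\ker\sigma_1$ is open and normal in $U$. We
may take $U'_v=U_v$ wherever $\sigma_1$ is trivial.

\emph{Step 5: the system is not Eisenstein.} The centre of $G(\A_f)$ acts on the
cohomology of $\sigma_1$ and commutes with the Hecke operators. So
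$S_\q=\psi(\q)$ for an idele class character $\psi$ whose restriction to
$\widehat\OO_F^\times$ is the reduction of $\eta^{\pm1}$. The finite places with
$\psi_v(-1)=-1$ are exactly $\q_1$ and $\q_2$.

Suppose that the system is Eisenstein. Then $\alpha/\beta$ equals $-1$ at almost
all inert primes, so $\alpha/\beta=\omega$. Hence $\psi$ times the mod $p$
cyclotomic character equals $\beta^2\omega$. Evaluating at
$-1\in F_{\q_1}^\times$ gives $\psi_{\q_1}(-1)=1$, a contradiction.

Finally, twisting changes $\psi$ by a square. So different pairs
$\{\q_1,\q_2\}$ give systems that are not twists of each other.
\end{proof}

\subsection*{Proof of Theorem C}
Fix a maximal order of $D$. Let $U_0$ be the product of $\widehat\OO_F^\times$
with a principal congruence subgroup whose level is a prime of large residue
characteristic. Its groups $\Gamma_x$ are torsion-free.

For (1), let $\gamma\ne1$ be a power of $\eps$ lying in $U_0$. Then
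$u(\gamma)^2\neq1$, so Proposition \ref{pr:dih} applies to all but finitely many
$p$, with level prime to $p$.

For (2), take the level of $U_0$ prime to $p$. At each $v\mid p$, the maximal
order contains the integers of the unramified quadratic extension of $F_v$. These
contain an element of norm one and order $Nv+1$. The ratio of its eigenvalues has
order $(Nv+1)/2\geq3$ modulo $v$. By strong approximation there is a
$\gamma\in G(F)\cap U_0$ of reduced norm one that is close to these elements. It
is semisimple, noncentral and lies in a torsion-free lattice, so it is
loxodromic. Then $K=F(\gamma)$ is a field, and Proposition \ref{pr:dih}
applies.\qed

\subsection*{Proof of Corollary D}
Take $D=M_2(F)$. Scholze \cite[\S V.4]{Sc} attaches to each eigensystem in
$H^*(Y_U,\Fp)$ a semisimple representation $\bar\rho:G_F\to\GL_2(\Fp)$. For
almost all $\q$, Frobenius has characteristic polynomial
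$X^2-T_\q X+N(\q)S_\q$. For the systems of Theorem C(1), $\bar\rho$ is
irreducible because the system is not Eisenstein. It satisfies
$\bar\rho\cong\bar\rho\otimes\omega$ because the system is self-twist. So it is
induced from $G_K$.\qed

\section{Further questions}\label{s:rem}

\begin{enumerate}
\item \textbf{Does the formula hold for each eigensystem?} One expects the part
of the left side of Theorem B at a given maximal ideal to equal the contribution
of the corresponding Hecke characters mod $p$. Our argument sees a Hecke
character only through its restriction to the units. It cannot separate
characters that differ by an unramified twist.

\item \textbf{Is every dihedral representation modular?} For the same reason,
Corollary D does not identify which characters of $G_K$ occur. Serre's conjecture
for dihedral representations over imaginary quadratic fields is not proved here.
A formula for each eigensystem would be the natural route to it.
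\end{enumerate}

\begin{thebibliography}{99}
\bibitem{ARS1} P. Albin, F. Rochon and D. Sher, \emph{Resolvent, heat kernel, and
torsion under degeneration to fibered cusps}, Mem. Amer. Math. Soc. 269 (2021).
\bibitem{ARS2} P. Albin, F. Rochon and D. Sher, \emph{Analytic torsion and
R-torsion of Witt representations on manifolds with cusps}, arXiv:1411.1105.
\bibitem{BP} A. Bartel and A. Page, \emph{Vign\'eras orbifolds: isospectrality,
regulators, and torsion homology}, arXiv:2407.07240.
\bibitem{CV} F. Calegari and A. Venkatesh, \emph{A torsion Jacquet--Langlands
correspondence}, arXiv:1212.3847.
\bibitem{Ch} J. Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of
Math. 109 (1979).
\bibitem{Cl} L. Clozel, \emph{On the cuspidal cohomology of arithmetic subgroups
of $\mathrm{SL}(2n)$ and the first Betti number of arithmetic $3$-manifolds},
Duke Math. J. 55 (1987).
\bibitem{Fr} D. Fried, \emph{Analytic torsion and closed geodesics on hyperbolic
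manifolds}, Invent. Math. 84 (1986).
\bibitem{Hi} H. Hida, \emph{Global quadratic units and Hecke algebras}, Doc.
Math. 3 (1998).
\bibitem{LL} J.-P. Labesse and R. P. Langlands, \emph{$L$-indistinguishability
for $\mathrm{SL}(2)$}, Canad. J. Math. 31 (1979).
\bibitem{LS} J.-P. Labesse and J. Schwermer, \emph{On liftings and cusp
cohomology of arithmetic groups}, Invent. Math. 83 (1986).
\bibitem{Li} M. Lipnowski, \emph{The equivariant Cheeger--M\"uller theorem on
locally symmetric spaces}, arXiv:1312.2543.
\bibitem{LR} J. Lott and M. Rothenberg, \emph{Analytic torsion for group
actions}, J. Differential Geom. 34 (1991).
\bibitem{Lu} W. L\"uck, \emph{Analytic and topological torsion for manifolds with
boundary and symmetry}, J. Differential Geom. 37 (1993).
\bibitem{Mu} W. M\"uller, \emph{Analytic torsion and R-torsion of Riemannian
manifolds}, Adv. Math. 28 (1978).
\bibitem{Pe} A. Perucca, \emph{Prescribing valuations of the order of a point in
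the reductions of abelian varieties and tori}, J. Number Theory 129 (2009).
\bibitem{Ra1} C. S. Rajan, \emph{On the non-vanishing of the first Betti number
of hyperbolic three manifolds}, Math. Ann. 330 (2004).
\bibitem{Ra2} C. S. Rajan, \emph{On isospectral arithmetical spaces}, Amer. J.
Math. 129 (2007).
\bibitem{Sc} P. Scholze, \emph{On torsion in the cohomology of locally symmetric
varieties}, Ann. of Math. 182 (2015).
\bibitem{Vi} M.-F. Vign\'eras, \emph{Vari\'et\'es riemanniennes isospectrales et
non isom\'etriques}, Ann. of Math. 112 (1980).
\end{thebibliography}

\end{document}
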